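# Phase transition for the interchange and quantum Heisenberg models on supercritical percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cycle-weighted interchange process on bond percolation in $\mathbb Z^d$, $d\ge3$. For every $p>p_c$ and every weight $\theta>0$, at low temperature nearly all sites of the infinite cluster lie on long cycles. Consequently the diluted spin-$\frac12$ Heisenberg ferromagnet is spontaneously magnetized all the way down to the percolation threshold, and its magnetization tends to the density of the infinite cluster as the temperature tends to zero. The proof combines a correlation inequality for cycle-free routings of Eulerian graphs with a local equilibrium estimate that survives the cycle weights.

## 1 Introduction

The interchange process swaps the contents of the two ends of each edge of a graph at rate one. Weighting the resulting permutation by $2^{\#\text{cycles}}$ gives Tóth's representation [T] of the quantum Heisenberg ferromagnet, in which long cycles mean magnetic order. Adamczak, Kotowski and Miłoś [AKM] proved a phase transition for general weights $\theta$ on the Hamming graph and pointed to $\mathbb Z^d$ as the major open case. For the ferromagnet on $\mathbb Z^d$, $d\ge3$, order at low temperature was recently established in [O1].

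We ask whether this order needs a perfect lattice or only a connected three-dimensional medium. The classical test is dilution. Here there is no reflection positivity, and Griffiths' inequality fails [HS], so the model cannot be compared with a more regular one. Moreover, a percolation cluster contains arbitrarily large traps, inside which no order can be expected at a fixed temperature.

**Main result.** *Keep each bond of $\mathbb Z^d$, $d\ge3$, with probability $p$. The Heisenberg ferromagnet on the remaining graph is magnetized at low temperature if $p>p_c$, and at no positive temperature if $p<p_c$.*

We now give precise statements. Let $\omega$ be Bernoulli bond percolation, with law $\mathbf P$, and let $P_\infty=P_\infty(p)$ be the density of the infinite cluster. Put $V_N=[-N,N]^d\cap\mathbb Z^d$ and
$$H_N=\sum_{xy\subset V_N\text{ open}}\big(\tfrac12-2\,\mathbf S_x\cdot\mathbf S_y\big),\qquad f(\beta,h)=\lim_{N\to\infty}\frac{1}{|V_N|}\mathbf E\log\operatorname{Tr}e^{-\beta H_N+2h\sum_xS^3_x},$$
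where the $\mathbf S_x$ are spins $\frac12$. The limit exists by the usual subadditivity argument. The spontaneous magnetization is $m^*(\beta,p)=\partial_hf(\beta,0+)$.

**Theorem 1.1.** *Let $d\ge3$. Then $m^*(\beta,p)\le P_\infty(p)$ for all $\beta$ and $p$. If $p>p_c$, then*
$$\lim_{\beta\to\infty}m^*(\beta,p)=P_\infty(p)>0 .$$

This follows from a theorem about cycles. On each open edge of $V_{2N}$ put a Poisson process of *bridges* of rate $2$ on the time interval $[0,\beta)$. Each bridge independently swaps its ends or does nothing, with probability $\frac12$ each. Call this law $\mathcal B$ and the resulting permutation $\sigma$.

A cycle of $\sigma$ is *inner* if it is contained in $V_N$. For $\theta>0$ let $\mu$ have density proportional to $\theta^{\#\text{inner cycles}}$ with respect to $\mathcal B$, and set $\Theta=\max(\theta,\theta^{-1})$. Let $\eta_0$ be the union of the inner cycles.

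**Theorem 1.2.** *Let $d\ge3$, $p>p_c$, $\theta>0$ and $\varepsilon>0$. There is $\beta_0$ such that for all $\beta\ge\beta_0$,*
$$\limsup_{N\to\infty}|V_N|^{-1}\,\mathbf E\,\mu(|\eta_0|)\le1-P_\infty+\varepsilon .$$

**Interchange process.** Take $\theta=1$ and run the process on all of $\omega$. A finite cycle through $x$ is an inner cycle once $x$ is far from the boundary of $V_N$. Hence for $\beta\ge\beta_0$ the cycle of the origin is infinite with annealed probability at least $P_\infty-\varepsilon$.

**Outline of proof strategy.** Call the space-time points traced by inner cycles *holes*.

Fix a test set $T$ and reveal the inner cycles that avoid it. We show that the probability that $T$ consists of holes is then at most a product of return probabilities of a random walk (Section 2). These are small if $T$ is well connected to the boundary through non-holes. We therefore place $T$ on the outer rim of a region rich in holes. Only the side poor in holes is used, so nothing needs to be known about traps.

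This fails if the rim is a sharp wall, and excluding such walls is the main task (Section 4). During a time $\tau\ll m^2$, a cube of side $m$ is visited by only $O(m^d)$ particles. The cycle weight can therefore bias it by at most $e^{O(m^d)}$, whereas maintaining a wall costs $e^{-c\tau m^{d-1}}$. So the holes are in local equilibrium, and the rim contains regions of small but definite hole density. Section 5 finds many such regions and applies the test to them, using the renormalization of Section 3.

**Related works.**

- For $p=1$, positivity of $m^*$ is proved for all spins in [O1], and Bloch's law for translation-invariant couplings in [O2]. We take three ideas from [O1]: revealing the cycles that avoid a set of pins, the determinant formula for what remains (Lemma 2.1(i), see also [DLM]), and testing on sparse sets. The product bound in [O1] comes from stable polynomials [BBL]. It is specific to $\theta=2$ and feeds an induction on pins that is run at every point of the lattice. We replace it by Lemma 2.1(ii) and use no such induction.
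- For $\theta=1$ and $p=1$, Elboim and Sly [ES] found infinite cycles when $d\ge5$. Long cycles on the complete graph and on sparse random graphs are studied in [S], [Po] and [K].
- The classical XY model on percolation clusters was treated by Dario and Garban [DG], building on [GS] and on correlation inequalities. See also [DM].
- Section 4 adapts the superexponential estimates of hydrodynamic theory [KOV]. The binary trees of Section 5 follow [R].

**Further research and open questions.** We expect the method to extend to higher spins and general random couplings, but do not carry this out. We obtain no useful bound on the Curie temperature as $p\downarrow p_c$. We also do not prove that the transition point is unique.

## 2 Routings and the random walk: preliminaries

A *network* is a finite directed multigraph in which every vertex has equal in-degree and out-degree. Some edges may lack a tail (*sources*) or a head (*sinks*). A *routing* chooses, at every vertex, a bijection from incoming to outgoing edges. It splits the edges into cycles and source-to-sink paths.

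Suppose that a cycle-free routing exists, and let $\nu$ be the uniform law on such routings. The *walk* moves from an edge to a uniformly chosen outgoing edge of its head, and stops at a sink.

**Lemma 2.1.**

*(i) Under $\nu$, the path from a source ends at the same sink, in law, as the walk from that source.*

*(ii) If $A$ is a set of sources and $B$ a set of sinks, then*
$$\nu(\text{all paths from }A\text{ end in }B)\le\prod_{a\in A}u(a),$$
*where $u(e)$ is the probability that the walk from $e$ ends in $B$.*

*Proof.* (i) Let $\Pi$ be the successor matrix of a uniform routing, indexed by edges. Its mean $K$ is the transition matrix of the walk. For a source $a$ and a sink $b$, let $\Xi$ have the single nonzero entry $\Xi(b,a)=z$. Then
$$\det(I-\Pi-\Xi)=\mathbf 1_{\{\text{no cycle}\}}\big(1-z\mathbf 1_{\{\text{the path from }a\text{ ends at }b\}}\big).$$

Each minor of $\Pi+\Xi$ is identically zero or a signed product of minors of independent blocks, one for each vertex and one for $\Xi$. The mean of a minor of a uniform permutation matrix equals the same minor of its mean, since both vanish for orders at least two. So the left side has mean $\det(I-K-\Xi)$.

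Taking $z=0$ shows that $G=(I-K)^{-1}$ exists. Now $\det(I-K-\Xi)=\det(I-K)(1-zG(a,b))$ gives (i).

(ii) We use induction on the number of edges. Choose $a\in A$ with $u(a)$ minimal. We may assume $0<u(a)<1$, so $a$ has a head $v$, of degree $k$ say. Condition on the edge $b$ that follows $a$, and merge $a$ with $b$. This leaves the law $\nu$ of a smaller network. Let $u_b$ be its hitting function. It suffices to show that
$$\mathbb E\prod_{s\in A}u_b(s)\le\prod_{s\in A}u(s).$$

For $k=1$ nothing changes. For $k\ge2$ the new transition matrix is $K+\varphi\psi_b^{\mathsf T}$, where
$$\varphi=\mathbf 1_a-\tfrac1{k-1}\mathbf 1_{\{\text{other edges into }v\}},\qquad\psi_b=\mathbf 1_b-\tfrac1k\mathbf 1_{\{\text{edges out of }v\}}.$$
Hence $u_b=u+t_b\alpha$, with $\alpha=G\varphi$ and $t_b=\psi_b\cdot u_b$.

The columns of $K$ sum to one, except for those of sources, which vanish. Thus $\sum_{s\text{ source}}G(s,e)=1$ for every edge $e$. It follows that $\alpha(s)\le0$ for sources $s\neq a$, and that $\alpha$ sums to zero over the sources. If $\alpha(a)=0$, nothing changes. Otherwise (i) gives $\mathbb Et_b=0$.

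Put $x=\alpha(a)/u(a)$ and $y=\sum_{s\in A\setminus\{a\}}|\alpha(s)|/u(s)$. Minimality of $u(a)$ gives $0\le y\le x$. With $t=t_b$,
$$\prod_{s\in A}\frac{u_b(s)}{u(s)}\le(1+xt)e^{-yt}\le1+(x-y)t .$$
The last inequality is equivalent to $(e^{yt}-1-yt)+(x-y)t(e^{yt}-1)\ge0$, which holds for all real $t$. Taking expectations finishes the proof. ∎

Now take a network without sources or sinks, and declare some vertices *absorbing*. Call a cycle inner if it avoids them, and give a routing the weight $\theta^{\#\text{inner cycles}}$. Let $W$ be the set of edges on inner cycles.

For a set $T$ of edges, let $W_T$ be the set of edges on those inner cycles that avoid $T$. Let $u_T(v)$ be the probability that the walk from the vertex $v$, on the network with $W_T$ deleted, uses an edge of $T$ before reaching an absorbing vertex. In particular $u_T=0$ at absorbing vertices. Write $e^-$ and $e^+$ for the tail and head of $e$.

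**Proposition 2.2.** *We have*
$$\sum_{e\notin W_T\cup T}\big(u_T(e^+)-u_T(e^-)\big)^2\le|T|.\tag{2.1}$$
*For $\xi>0$, the weighted probability that $T\subset W$ and $\sum_{e\in T}u_T(e^+)\le\xi|T|$ is at most $(\Theta\xi)^{|T|}$.*

*Proof.* Delete $W_T$. Let $\hat u(e)=1$ for $e\in T$ and $\hat u(e)=u_T(e^+)$ otherwise. At each vertex $v$, either $u_T(v)=0$ or $u_T(v)$ is the average of $\hat u$ over the outgoing edges. In both cases
$$\sum_{e^-=v}(\hat u(e)-u_T(v))^2=\sum_{e^-=v}\hat u(e)^2-\sum_{e^+=v}u_T(e^+)^2 .$$
Summing over $v$ gives (2.1).

Next condition on the inner cycles that avoid $T$, and delete them. Cut the edges of $T$ and the absorbing vertices into sinks and sources. The rest of the routing has law $\nu$ tilted by $\theta^j$, where $0\le j\le|T|$ counts the inner cycles through $T$. Its density with respect to $\nu$ is thus at most $\Theta^{|T|}$. If $T\subset W$, all paths from $T$ end in $T$. Apply Lemma 2.1(ii) and the arithmetic–geometric mean inequality. ∎

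## 3 Renormalization

For a cube $Q$, let $kQ$ be the concentric cube with $k$ times its side. Put $Q^+=3Q$ and $Q^*=9Q$. Cubes of a partition are *adjacent* if they share a face. Set
$$\zeta=\frac{P_\infty}{100},\qquad\kappa_n=\frac{2^{-n}\zeta}{4\cdot3^d},\qquad\lambda_n=\Lambda^n,\qquad h_n=\lambda_1\cdots\lambda_n .$$
The integer $\Lambda$ is chosen so that $\kappa_n\lambda_n>3d\cdot201^d$ for all $n\ge1$.

Start from a partition of $\mathbb Z^d$ into equal cubes, the *boxes of level* $0$. Group $\lambda_n^d$ boxes of level $n-1$ into each box of level $n$. The *children* of a level-$n$ box $Q$ are the level-$(n-1)$ boxes contained in $Q^+$.

The *route* between two children changes the coordinates one after another. It has length at most $3d\lambda_n$. If its endpoints are independent and uniform, it visits a given child with probability at most $d\lambda_n^{1-d}$.

Given a set $\mathcal G_{n-1}$ of boxes, call $Q$ *passable* if this random route leaves $\mathcal G_{n-1}$ with probability at most $\kappa_n$. Its *core* consists of the children from which at least $\frac34$ of the routes stay in $\mathcal G_{n-1}$. The core misses at most a fraction $4\kappa_n$ of the children.

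A *tower* is a sequence $(\mathcal G_n)$ in which every box of $\mathcal G_n$ is passable with respect to $\mathcal G_{n-1}$. For $Q\in\mathcal G_n$ we use two further notions.

- A box is *linked* to $Q$ if a path of at most $9d\lambda_n$ boxes of $\mathcal G_{n-1}$, inside $5Q$, joins it to the core of $Q$.
- A box inside $Q$ is *deep* if it, and every intermediate box containing it, is in the core of the next box containing it. At any level, at most a fraction $\zeta$ of the boxes inside $Q$ are not deep.

**Lemma 3.1.** *Let $\mathcal E$ be a finite measure on $\mathbb Z^d$. Suppose that $U:\mathcal G_0\to\mathbb R$ satisfies $|U(q)-U(q')|^2\le R\,\mathcal E(q^*\cup q'^*)$ for adjacent $q,q'$. Define $U(Q)$ recursively as the average of $U$ over the core. There are numbers $\gamma_n=h_n^{2-d+o(1)}$, depending only on $d$ and $\Lambda$, such that for $Q\in\mathcal G_n$:*

*(i) $|U(Q)-U(Q')|^2\le R\gamma_n\,\mathcal E(Q^*\cup Q'^*)$ if $Q'\in\mathcal G_n$ is adjacent to $Q$;*

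*(ii) $|U(a)-U(Q)|^2\le R\gamma_n\,\mathcal E(Q^*)$ if $a$ is linked to $Q$;*

*(iii) $\sum_q|U(q)-U(Q)|^2\le R\,h_n^{2+o(1)}\mathcal E(Q^*)$, the sum being over deep boxes of level $0$.*

*Proof.* Let $R_0=R$, and suppose (i) holds at level $n-1$ with $R_{n-1}$ in place of $R\gamma_{n-1}$. Along a self-avoiding path of $k$ boxes of $\mathcal G_{n-1}$, the squared increment of $U$ is at most $2kR_{n-1}\sum\mathcal E(q^*)$, summed over the path. Averaged over the routes that stay in $\mathcal G_{n-1}$, this is at most $C\lambda_n^{2-d}R_{n-1}\mathcal E(Q^*)$.

Any two core children are both joined by such routes to at least half of all children. Hence the variance of $U$ over the core obeys a bound of the same form. The cores of adjacent boxes share at least half of their children, so (i) holds with $R_n=C\lambda_n^{2-d}R_{n-1}$.

A linked box is joined to every core child by a path of length at most $C\lambda_n$. This gives (ii) with constant $C\lambda_nR_{n-1}$. So we may take $\gamma_n=C^n\lambda_n^{d-1}h_n^{2-d}$.

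For (iii), apply (ii) along the chain of boxes containing $q$ and use Cauchy–Schwarz. The sum is at most $CnR\sum_{j\le n}\gamma_jh_j^d\,\mathcal E(Q^*)$. ∎

**Lemma 3.2.** *Suppose that $Q$ is not passable and is adjacent to $Q'\in\mathcal G_n$. Then $Q$ has two children outside $\mathcal G_{n-1}$, at least $100$ of their side lengths apart, each adjacent to a box linked to $Q'$.*

*Proof.* At least half of the children of $Q$ lie in the core of $Q'$. Choose $c$ uniformly among these, and $a,b$ uniformly among all children of $Q$. Follow the routes from $c$ to $a$ and from $a$ to $b$.

This path leaves $\mathcal G_{n-1}$ with probability more than $\kappa_n$, and visits any given box with probability at most $3d\lambda_n^{1-d}$. So more than $201^d$ boxes occur as its first exit point. The box preceding a first exit point is linked to $Q'$. ∎

**Lemma 3.3.** *Suppose the event $q\in\mathcal G_0$ depends only on independent variables attached to $q^*$. Let $\mathcal G_n$ consist of all passable boxes. There is $p_*=p_*(d,\Lambda)>0$ such that $\mathbb P(q\notin\mathcal G_0)\le p_*$ for all $q$ implies $\mathbb P(Q\notin\mathcal G_n)\le e^{-2^n}$ for all $Q$ and $n$.*

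*Proof.* The event $Q\in\mathcal G_n$ depends only on $Q^*$. A box that is not passable has two children $q,q'\notin\mathcal G_{n-1}$ with $q^*\cap q'^*=\emptyset$. The failure probabilities therefore satisfy $p_n\le(3\lambda_n)^{2d}p_{n-1}^2$, and $\sum_n2^{-n}\log(3\lambda_n)<\infty$. ∎

## 4 Local equilibrium

### 4.1 The setting and main result

A site is *$n$-large* if its open cluster has diameter at least $n$ in the supremum norm. A cube $Q$ of side $n$ is *sound* if at least $P_\infty n^d/2$ of its sites are $n$-large, and all $n$-large sites of $Q^+$ lie in one component $\Gamma(Q)$ of $\omega$ restricted to $5Q$. We use the following standard estimates for $p>p_c$ ([G, Chapters 7 and 8], [Pi]):
$$\mathbf P(Q\text{ is not sound})+\mathbf P(0\text{ is }n\text{-large and its cluster is finite})\le Ce^{-cn}.\tag{4.1}$$

**Parameters.** Level-$0$ boxes have side $w$, and level-$n$ boxes have side $\ell_n=wh_n$. We choose in turn:

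1. a large $w$;
2. a small $\delta_*$, and then $\delta=\min(\varepsilon/4,\,P_\infty\delta_*/32)$;
3. a large level $n_0$;
4. a much larger level $n_2$.

Unless stated otherwise, $o(1)$ refers to $n_2\to\infty$. Put
$$\ell=\ell_{n_2},\qquad M=\lceil\ell^{1/(2d)}\rceil,\qquad m=M\ell,\qquad r=mM^{-1/8},\qquad\tau_0=\lceil\log^2w\rceil+2 .$$
Let $\tau$ be the multiple of $\tau_0$ nearest to $m^2M^{-1/2}$. We assume $\beta>\tau$ and $N\gg m$.

Let $n_1$ be the largest level with $\ell_{n_1}\le\ell^{c_1}$, where $c_1=c_1(d)$ is small, and put $L=\ell_{n_1}$. Every exponent $C$ in an expression $L^C$ below depends only on $d$, and $c_1$ is chosen so that $L^C\le M^{1/4}$.

Boxes of level $n_1$ are *cells* and boxes of level $n_2$ are *blocks*. We group the blocks into *districts* of side $m$. Let $\mathcal C$ be the set of $L$-large sites. It is a union of clusters and contains the infinite one.

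The trajectory of a particle during $[0,\tau]$ is a *strand*. Let $\eta_s$ be the image of $\eta_0$ at time $s$; its elements are the *holes*. The hole density of a box is
$$\rho_s(Q)=|\eta_s\cap\mathcal C\cap Q|\,/\,|\mathcal C\cap Q| .$$

Cut $[0,\tau]$ into *slabs* of length $\tau_0$. Times in the first unit of a slab are *admissible*, and the last unit is its *mixing interval*. For admissible $s$, let $t(s)$ be the start of the next mixing interval.

**Mixers.** In each cell fix $\lfloor L^{1/3}\rfloor$ boxes of level $n_0$, called *locations*, at distance at least $L^{1/2}$ from each other and from the boundary of the cell.

Take a sound location $Q$ with $Q^*\subset V_{2N}$, a mixing interval $I$, and $\Gamma=\Gamma(Q)$. Consider the event that during $I$ no bridge joins $\Gamma$ to its complement and the bridges inside $\Gamma$ produce the permutation $\pi$. Since $\Gamma$ is connected and of bounded size, the $\mathcal B$-probability $q(\pi)$ of this event is bounded below in terms of $\ell_{n_0}$.

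On this event, use an auxiliary independent variable to declare $(Q,I)$ a *mixer* with probability $p_0/(|\Gamma|!\,q(\pi))$, where $p_0=p_0(\ell_{n_0})>0$ is small. Under $\mathcal B$ a mixer then occurs with probability exactly $p_0$, and its permutation is uniform.

**Clear boxes.** A level-$0$ box $q$ is *clear* at an admissible time $s$ if:

- it is sound;
- every open edge of $q^*$ carries between $1$ and $w$ bridges during $[s,t(s)]$;
- no time-ordered path of these bridges joins the boundary of $q^*$ to $5q$;
- $\eta_s\cap\mathcal C\cap q^*=\emptyset$.

If $q$ is clear, no hole visits $\mathcal C\cap5q$ during $[s,t(s)]$. Choose $w$ large enough that the first three conditions fail with $\mathbf P\otimes\mathcal B$-probability at most $p_*/2$. Then choose $\delta_*$ with $2\delta_*|q^*|\le p_*/2$.

Let $\mathcal G_0$ be the set of clear boxes. For $0<n<n_1$ let $\mathcal G_n$ be the set of passable boxes.

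**Regular boxes.** A location $Q$ is *ripe* at time $s$ if:

- it is sound and $\Gamma(Q)\subset\mathcal C$;
- for $n_0<n\le n_1$, all children of the level-$n$ box containing $Q$ lie in $\mathcal G_{n-1}$;
- $|\eta_s\cap\Gamma(Q)|$ exceeds the number of bridges leaving $\Gamma(Q)$ during $[s,t(s)]$ by at least $\delta|\Gamma(Q)|/20$.

The last condition ensures that at least a fraction $\delta/20$ of $\Gamma(Q)$ consists of holes at time $t(s)$.

A cell $\Delta$ is *regular* at time $s$ if it is sound and both of the following hold.

- If $\rho_s(\Delta)\le\delta_*$, then $\Delta$ is passable.
- If $\delta/4\le\rho_s(\Delta)\le\delta_*$, then $\Delta$ contains at least $L^{1/4}$ mixers in this slab, and at least half of them are at ripe locations.

Given $\omega$, this depends only on $\eta_s\cap\mathcal C\cap\Delta^*$ and on the bridges and auxiliary variables in $\Delta^*\times[s,t(s)+1]$.

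For $n_1<n\le n_2$, a level-$n$ box $Q$ is *smooth* if $|\rho_s(q)-\rho_s(Q)|\le2^{-n}\delta/10$ for all its children $q$. It is *regular* if it is smooth and has at most $\kappa_n\lambda_n^{d-1}/d$ irregular children.

For $n_1\le n\le n_2$, let $\mathcal G_n$ be the set of regular boxes with $\rho_s\le\delta_*/2+2^{-n}\delta/10$. Then $(\mathcal G_n)_{n\le n_2}$ is a tower for each admissible $s$.

**Tame districts.** Give $\eta_s$ the uniform law on the $a$-element subsets of $\mathcal C\cap\Delta^*$, and sample the later bridges from $\mathcal B$. Call the cell $\Delta$ *typical* if the probability that it is irregular, maximized over $a$ and integrated over $s\in[0,1]$, is at most $m^{-d-3}$. This is a local property of $\omega$, and it implies that $\Delta$ is sound.

For a cube $B$, consider the process that uses only the bridges inside $B$. For each of its strands, count the maximal number of non-overlapping time intervals over which it moves a distance at least $r$. Let $F(B)$ be the sum of these counts.

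For a district $z$ and $0\le j\le J=32d+18$, let $B_j$ be $7z$ enlarged by $j(\lceil r\rceil+1)$, and put $a_j=m^dM^{(j-1)/8}$. We call $z$ *tame* if:

- **(T0)** all cells in $z^*$ are typical;
- **(T1)** there are at most $4d\,9^d\Theta\tau m^d$ bridges in $z^*\times[0,\tau]$;
- **(T2)** $F(B_j)\le a_j$ for $0\le j\le J$;
- **(T3)** at some admissible time, at most $M^{d-5/4}$ blocks in $z^+$ are irregular.

**Proposition 4.1.** *There is $\chi=o(1)$, independent of $N$ and $\beta$, with the following property. If $Y$ is a set of districts at mutual distance at least $90m$, with $z^*\subset V_{2N}$ for all $z\in Y$, then*
$$\mathbf E\,\mu(\text{no district of }Y\text{ is tame})\le\chi^{|Y|}.$$

The proof is given in Section 4.4.

### 4.2 Cells

**Lemma 4.2.** *If $n_0$ is large enough, a cell is typical with $\mathbf P$-probability at least $1-O(L^{-A})$ for every $A$.*

*Proof.* Call a probability *negligible* if it is $O(L^{-A})$ for every $A$. Let $\eta_s$ be Bernoulli with density $\rho$, independent of $\omega$ and of the bridges. We claim that the annealed probability that $\Delta$ is irregular is negligible, uniformly in $\rho$ and $s$.

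Up to a negligible event, $\Delta$ is sound and $|\rho_s(\Delta)-\rho|<\delta/8$. So we may assume $\rho\le2\delta_*$. Strengthening the last condition of clearness to $\eta_s\cap q^*=\emptyset$ only shrinks the tower, and Lemma 3.3 then applies. Since $\log\ell_n=O(n^2)$, up to a negligible event all boxes in $\Delta^+$ of side between $L^{1/4}$ and $L$ are passable. This gives the first requirement of regularity.

For the second we may assume $\rho\ge\delta/8$. By (4.1), up to a negligible event every $L^{1/4}$-large site of $\Delta$ is in $\mathcal C$. What remains of ripeness is then implied by an event determined within distance $9L^{1/3}$ of the location. These events are independent for different locations. Each has probability at least $\frac9{10}$ if $n_0$ is large, by (4.1), Lemma 3.3 and the law of large numbers. Each sound location independently carries a mixer with probability $p_0$. Chernoff's bound proves the claim.

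The Bernoulli law with $\rho=a/|\mathcal C\cap\Delta^*|$ gives exactly $a$ holes in $\mathcal C\cap\Delta^*$ with probability at least $(|\Delta^*|+1)^{-1}$. Only polynomially many such $\rho$ can occur. Sum over them and apply Markov's inequality to $\omega$. ∎

### 4.3 The cycle weight and a logarithmic Sobolev inequality

**Lemma 4.3.** *Let $D$ be a union of disjoint cubes. Condition on all bridges except those inside these cubes during $[0,\tau]$. The number $n_D$ of strands that visit $D$, and the set of sites they occupy at each time, are then determined. The conditional law $\mu$ of the remaining bridges has density at most $\Theta^{n_D}$ with respect to $\mathcal B$.*

*Proof.* The conditioning determines the strands that never visit $D$, and hence also the sites occupied by the others. It determines the cycles that use only the former strands. At most $n_D$ cycles remain. ∎

Consider functions $f$ of a set $\eta$ of sites, with $\eta$ uniformly distributed. Let $\eta^{xy}$ be $\eta$ with $x$ and $y$ exchanged, and put
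$$\mathcal D_B(f)=\sum_{xy\subset B\text{ open}}\mathbb E\big(f(\eta^{xy})-f(\eta)\big)^2 .$$

**Lemma 4.4.** *Let $Q$ have level $n\in[n_1,n_2]$, and suppose all cells in $13Q$ are sound. Let $V$ be a function of $\eta\cap K$, where $K=\mathcal C\cap Q^*$. Then*
$$\mathbb E[Vf^2]\le L^C\ell_n^2\,\mathcal D_{13Q}(f)+\mathbb E[f^2]\max_a\log\mathbb E\big[e^V\,\big|\,|\eta\cap K|=a\big].$$

*Proof.* Condition on $\eta\setminus K$ and on $|\eta\cap K|$. By the entropy inequality, it suffices to bound the mean conditional entropy of $f^2$ by the first term on the right. The logarithmic Sobolev inequality of Lee and Yau [LY] for the Bernoulli–Laplace model bounds this entropy by
$$\frac{C\log|K|}{|K|}\sum_{x,y\in K}\mathbb E\big(f(\eta^{xy})-f(\eta)\big)^2 .$$

Join the cell of $x$ to the cell of $y$ by changing coordinates one after another. By soundness, $x$ and $y$ are joined by a self-avoiding open path within distance $2L$ of these cells, of length at most $L^C\ell_n$. The transposition of $x$ and $y$ is a product of transpositions along this path, using each edge at most twice. A given edge is used by at most $L^C\ell_n^{d+1}$ pairs. Since $|K|\ge P_\infty\ell_n^d/2$, Cauchy–Schwarz gives the claim. ∎

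### 4.4 Proof of Proposition 4.1

Classify the districts of $Y$ by the first of (T0)–(T3) that fails. For (T2), also record the largest $j$ that fails. There are boundedly many classes, so it suffices to treat the case in which all districts of $Y$ are in one class.

**(T0).** Use Lemma 4.2 and the independence of $\omega$ in distant districts. From now on $\omega$ is fixed.

**(T1).** Adding a bridge changes the weight by a factor of at most $\Theta$. So the positions of the bridges are stochastically dominated by a Poisson process of rate $2\Theta$ [GK]. Apply Chernoff's bound.

**(T2).** Condition (T1) implies $F(B_J)\le a_J$. So for some $j<J$ we have $F(B_j)>a_j$ and $F(B_{j+1})\le a_{j+1}$ in every district of $Y$.

A strand that visits $B_j$ either starts in $B_{j+1}$ or contributes an interval to $F(B_{j+1})$. For $D=\bigcup_{z\in Y}B_j$ this gives
$$n_D\le|Y|(9^dm^d+a_{j+1})\le C|Y|m^dM^{j/8}.$$
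By Lemma A.1, each event $F(B_j)>a_j$ has $\mathcal B$-probability at most $\exp(-cm^dM^{(j+1)/8})$. These events are independent under $\mathcal B$, and Lemma 4.3 bounds their joint probability by $e^{-m^d|Y|}$.

**(T3).** Let $D=\bigcup_{z\in Y}B_0$ and condition as in Lemma 4.3. By (T2) we may assume $n_D\le Cm^d|Y|$. We work under $\mathcal B$. Fix any subset of these $n_D$ strands, and let $\eta_s$ denote its position. Inside $D$ it evolves by the symmetric exclusion generator $\mathcal L$. The conditioned bridges only permute its state space.

Let $g_{\Delta,s}(\eta)$ be the probability that $\Delta$ is irregular at time $s$ given $\eta_s=\eta$, and put $g_{\Delta,s}=0$ if $s$ is not admissible. Let $S_n(\eta)$ count the non-smooth boxes of level $n$. All sums and counts here run over boxes in $\bigcup_{z\in Y}4z$. Define
$$V_s(\eta)=L^{-C_1}\Big(\sum_\Delta g_{\Delta,s}(\eta)+\sum_{n_1<n\le n_2}\ell_n^{d-2}S_n(\eta)\Big).$$

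Apply Lemma 4.4 to each function $g_{\Delta,s}\in[0,1]$, using $e^g\le1+2g$ and typicality. Apply it also to each function $L^{-1}\ell_n^d\,\mathbf 1_{\{Q\text{ is not smooth}\}}$. By Hoeffding's inequality for sampling without replacement, the event in this indicator has conditional probability at most $\exp(-\ell_n^d\ell^{-o(1)})\le\exp(-2\ell_n^d/L)$.

Summing, for $C_1=C_1(d)$ large we get
$$V_s\le-\mathcal L+c_s\quad\text{as quadratic forms},\qquad\int_0^\tau c_s\,ds\le|Y| .$$
The Feynman–Kac semigroup therefore has $\ell^2$ norm at most $e^{|Y|}$. The state space has $2^{n_D}$ elements, so
$$\mathcal B\Big[\exp\int_0^\tau V_s(\eta_s)\,ds\Big]\le2^{n_D/2}e^{|Y|}.\tag{4.2}$$

For admissible $s$, let $X_s$ count the irregular cells, and put $G_s=\sum_\Delta g_{\Delta,s}(\eta_s)$. Split the cells into $9^d$ classes, so that the sets $\Delta^*$ within each class are disjoint. Fix a class and a phase $\phi\in[0,1]$, and go through the times $\phi,\phi+\tau_0,\dots$ in order. At each of them, the indicators of irregularity are conditionally independent given the past, with means $g_{\Delta,s}(\eta_s)$. Hence the exponential of the sum of the terms (indicator $-\,2g_{\Delta,s}$) has mean at most one. Jensen's inequality over classes and phases gives
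$$\mathcal B\Big[\exp\Big(9^{-d}\int_{\text{admissible}}(X_s-2G_s)\,ds\Big)\Big]\le1.\tag{4.3}$$

Apply Markov's inequality to (4.2) and (4.3), sum over the $2^{n_D}$ subsets, and use Lemma 4.3. Outside an event of $\mu$-probability at most $e^{-m^d|Y|}$, every subset satisfies
$$\int_{\text{admissible}}\Big(L^{d-2}X_s+\sum_n\ell_n^{d-2}S_n(\eta_s)\Big)ds\le L^Cm^d|Y| .$$
In particular this holds for the true holes. So for some $z\in Y$ and some admissible $s$, the contribution of $4z$ to the integrand is at most $L^Cm^d/\tau$.

Let $I_n$ count the irregular level-$n$ boxes obtained from the blocks of $z^+$ by repeatedly taking children, and let $S_n$ now refer to $4z$ alone. Every box is a child of $3^d$ boxes. The definition of regularity gives
$$I_n\le S_n+\frac{3^dd}{\kappa_n\lambda_n^{d-1}}I_{n-1},\qquad\text{so}\qquad\ell_n^{d-2}I_n\le\ell_n^{d-2}S_n+\ell_{n-1}^{d-2}I_{n-1}.$$
Thus $I_{n_2}\le L^Cm^d/(\tau\ell^{d-2})\le M^{d-5/4}$, and $z$ satisfies (T3). ∎

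## 5 Long cycles

### 5.1 The network

Let $\mathcal H$ record $\omega$, which mixers occur, and the positions of all bridges outside mixers. For those of these bridges that lie in mixing intervals, let it also record whether they swap.

Given $\mathcal H$, identify time $\beta$ with time $0$ and form a network. Its vertices are the bridges outside mixing intervals, the mixers, and an absorbing vertex of degree one at each point $(x,0)$ with $x\notin V_N$. Its edges are the pieces of trajectory between them. Under $\mathcal B$ the routing is uniform. So under $\mu$ it has the weighted law of Proposition 2.2, and $W$ consists of the edges carrying holes.

Until Section 5.3, $u$ is an arbitrary function on the vertices, with values in $[0,1]$, that vanishes at absorbing vertices. For each edge $e\notin W$, place the mass $(u(e^+)-u(e^-))^2$ at a site of $e^+$; for a mixer, use a site of its location. Call the resulting measure on $\mathbb Z^d$ $\mathcal E$. Let $u(x,s)$ be the value of $u$ at the first vertex met after $(x,s)$.

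Let $q$ be clear at time $s$, with $\Gamma(q)\subset\mathcal C$. The bridges meeting $\Gamma(q)$ during $[s,t(s)]$ are connected by boundedly many edges outside $W$. The squared oscillation of $u$ over them is therefore at most $R\,\mathcal E(q^*)$, with $R=R(w)$. Let $U_s(q)=u(x,s)$ for some $w$-large site $x\in q$. If $\Gamma(q)\not\subset\mathcal C$, put $U_s(q)=0$.

The sets $\Gamma(q)$ of adjacent clear boxes intersect. So Lemma 3.1 applies and defines $U_s$ on the whole tower.

Call a site of $Q\in\mathcal G_n$ *deep* if it lies in $\mathcal C$ and in a deep box of level $0$. Deep sites are not holes, and Lemma 3.1(iii) gives
$$\sum_{x\text{ deep in }Q}|u(x,s)-U_s(Q)|^2\le\ell_n^{2+o(1)}\mathcal E(Q^*)\qquad(n\to\infty).\tag{5.1}$$
The same holds if $u(x,s)$ is replaced by the value at the last bridge at $x$ before $t(s)$.

Suppose that $g$ is a mixer at a ripe location $Q$ in a cell $\Delta\in\mathcal G_{n_1}$. At least $P_\infty|Q|/4$ of its incoming edges come from deep sites of $Q$, and these are not in $W$. Average over them, then use (5.1) and Lemma 3.1(ii). For large $n_0$ we obtain
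$$|u(g)-U_s(\Delta)|\le\sum_{n=n_0}^{n_1}\ell_n^{-1/3}\,\mathcal E(Q_n^*)^{1/2},\tag{5.2}$$
where $Q_n$ is the level-$n$ box containing $Q$.

### 5.2 Ordered districts

A district $z$ is *exterior* if $z^*\cap V_N=\emptyset$. It is *ordered* if it is exterior, or if it is tame and has the following property. At some admissible time $s(z)$ there is a connected set $\mathcal O(z)$ of regular blocks in $z^+$, all with $\rho_{s(z)}\le\delta$, that misses at most $M^{d-1/8}$ blocks of $z^+$. This notion does not depend on $u$.

Put $U(z)=0$ if $z$ is exterior. Otherwise put $U(z)=U_{s(z)}(Q)$ for a fixed $Q\in\mathcal O(z)$.

By Lemma 3.1(i), if two blocks are joined by a path in $\mathcal G_{n_2}$ inside $z^+$, then the squared difference of their values is at most
$$M^d\ell^{2-d+o(1)}\mathcal E(4z)\le\ell^{-1/2+o(1)}\mathcal E(4z).\tag{5.3}$$

**Lemma 5.1.** *Let $z$ be tame and not exterior. Let $z'$ be ordered, and equal or adjacent to $z$.*

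*(i) At every time in $[0,\tau]$, the set $\mathcal C\cap z$ contains at most $2\delta m^d$ holes.*

*(ii) At every admissible time $s$, at least half of the blocks $Q\subset z$ satisfy $\rho_s(Q)\le\delta_*/2$ and, if they are regular,*
$$|U_s(Q)-U(z')|^2\le\ell^{-1/3}\mathcal E(z^*).$$

*Proof.* Suppose first that $z'$ is not exterior, and put $s'=s(z')$. Consider the strands that are in $\mathcal C\cap z$ at the given time. By (T2), all but $o(m^d)$ of them stay in $z$ throughout $[0,\tau]$. Since $z\subset z'^+$, counting the holes at time $s'$ proves (i).

Discard the following strands:

- those that leave $z$;
- those that at time $s'$ are not at a deep site of a block of $\mathcal O(z')$;
- those that meet more than $C\tau$ vertices.

By (T1), we can choose $C$ so that at most $3\zeta m^d$ strands are discarded in total.

By Markov's inequality, at least half of the blocks $Q\subset z$ contain, at time $s$, at most $8\delta\ell^d$ holes in $\mathcal C$ and at most $12\zeta\ell^d$ discarded strands. Such a block has $\rho_s(Q)\le16\delta/P_\infty\le\delta_*/2$. If it is regular, it lies in $\mathcal G_{n_2}$, and at least $P_\infty\ell^d/4$ retained strands sit at its deep sites.

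Take such a strand. Let $x$ and $x'$ be its positions at times $s$ and $s'$, and let $Q'$ be the block containing $x'$. Write $U_s(Q)-U(z')$ as the sum of the four differences
$$U_s(Q)-u(x,s),\quad u(x,s)-u(x',s'),\quad u(x',s')-U_{s'}(Q'),\quad U_{s'}(Q')-U(z').$$
Average their squares over these strands. By (5.1), the first and third contribute at most $\ell^{2-d+o(1)}\mathcal E(z^*)$. The strands are edge-disjoint paths outside $W$, so the second contributes at most $C\tau\ell^{-d}\mathcal E(z^*)\le C\ell^{-2/3}\mathcal E(z^*)$. The fourth is bounded by (5.3). This proves (ii).

If $z'$ is exterior, every strand that stays in $z$ starts at an absorbing vertex. It is not a hole, and $u$ vanishes at its starting point. The same argument applies with $s'=0$ and without the last two differences. ∎

Take $s=s(z)$ and a block of $\mathcal O(z)$ in part (ii). For adjacent ordered districts this gives
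$$|U(z)-U(z')|^2\le4\ell^{-1/3}\mathcal E(z^*\cup z'^*).\tag{5.4}$$

**Lemma 5.2.** *Let $z$ be tame but not ordered, and adjacent to an ordered district $z'$. There are an admissible $s$ and a cell $\Delta\subset z^+$, both independent of $u$, such that $\Delta\in\mathcal G_{n_1}$, $\delta/4\le\rho_s(\Delta)\le\delta_*$, and*
$$|U_s(\Delta)-U(z')|^2\le L^{-1/2}\mathcal E(z^*).$$

*Proof.* Take $s$ from (T3). A random route between two blocks of $z^+$ meets an irregular block with probability at most $dM^{-1/4}$. So some connected set $\mathcal O$ of regular blocks misses at most $M^{d-1/8}$ blocks of $z^+$.

The set $\mathcal O$ contains a block as in Lemma 5.1(ii). Since $z$ is not ordered, it also contains a block with $\rho_s>\delta$. Walk in $\mathcal O$ from the first of these towards the second, and stop at the first block $Q$ with $\rho_s(Q)\ge\delta/2$.

Adjacent regular blocks share a child, so their densities differ by less than $\delta/10$. Hence all blocks visited, including $Q$, lie in $\mathcal G_{n_2}$. Let $\Delta$ be a deep cell of $Q$. By smoothness, $|\rho_s(\Delta)-\rho_s(Q)|\le\delta/10$. The estimate follows from Lemma 5.1(ii), from (5.3), and from Lemma 3.1(ii) applied at the levels between $\Delta$ and $Q$. ∎

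**Lemma 5.3.** *For every district $z_0$ there are deterministic families $\mathcal Y_n$, $n\ge0$, with the following properties. The family $\mathcal Y_n$ consists of at most $C^{2^n}$ sets, each made of $2^n$ districts at mutual distance at least $90m$. If $z_0$ is not ordered, then some $Y\in\bigcup_n\mathcal Y_n$ consists of non-ordered districts $z$, each with an ordered neighbour $z'$, such that*
$$\sum_{z\in Y'}|U(z')|\le C\ell^{-1/6}\big(|Y'|\,\mathcal E(\mathbb Z^d)\big)^{1/2}\quad\text{for all }Y'\subset Y\text{ and all }u.\tag{5.5}$$
*The constant $C$ depends only on $d$ and $\Lambda$.*

*Proof.* Build a second tower. Its level-$0$ boxes are the districts, its set $\mathcal G_0$ consists of the ordered ones, and its higher sets consist of all passable boxes. By (5.4), Lemma 3.1 applies with $R=4\ell^{-1/3}$.

Let $Z_j$ be the level-$j$ box containing $z_0$. Only finitely many districts are not exterior. So all boxes of high enough level are passable, and $U(Z_j)\to0$.

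Let $n$ be the largest level at which $Z_{n+1}$ has a child outside $\mathcal G_n$. For $j>n$ the box $Z_j$ is in the core of $Z_{j+1}$. Follow a route from the core of $Z_{n+1}$ to such a child. It produces a box outside $\mathcal G_n$ that is adjacent to a box linked to $Z_{n+1}$.

Apply Lemma 3.2 to this pair, then to each of the two resulting pairs, and so on down to level $0$. The result is a binary tree, and we let $Y$ be its set of leaves. The number of possible trees is at most
$$(3\lambda_{n+1})^d\prod_{j=1}^n(3\lambda_j)^{2d\,2^{n-j}}\le C^{2^n}.$$
The separation in Lemma 3.2 gives the stated mutual distances. It also shows that any ball of radius $20mh_j$ contains at most $C2^j$ leaves.

For each leaf $z$, the district $z'$ starts a chain of boxes, each linked to the next, which eventually runs through the $Z_j$. If $Q$ is the level-$j$ box of this chain, then $Q^*$ lies within distance $20mh_j$ of $z$. By Lemma 3.1(ii) and Cauchy–Schwarz,
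$$\sum_{z\in Y'}|U(z')|\le\sum_{j\ge1}\big(R\gamma_j\cdot C2^j\,|Y'|\,\mathcal E(\mathbb Z^d)\big)^{1/2}.$$
The series $\sum_j(2^j\gamma_j)^{1/2}$ converges because $d\ge3$. ∎

### 5.3 Proof of Theorem 1.2

Let $k=\lceil\log^2m\rceil$ and $\xi=2\sum_{n\ge n_0}\ell_n^{-1/3}$. Take $n_0$ so large that $80\,\Theta\xi/\delta\le e^{-1}$.

Suppose that $z_0$ is not ordered, and take $Y\in\mathcal Y_n$ from Lemma 5.3. Either at least half of its districts are not tame, or a subset $Y'$ containing at least half of them is tame. Proposition 4.1 handles the first case.

In the second case, Lemma 5.2 assigns to each $z\in Y'$ a slab and a cell $\Delta_z$. There are at most $m^{d+3}$ choices for each $z$. Fix $Y$, $Y'$ and these choices, and let $\mathcal A$ be the event that they arise in this way.

Condition on $\mathcal H$ and choose a test set $T$ independently of the routing. In each prescribed cell and slab, pick $k$ distinct mixers uniformly. In each of these mixers, pick one incoming edge uniformly. Then $|T|=k|Y'|$.

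On $\mathcal A$ the cells are regular. So each successive mixer is ripe with conditional probability at least $\frac14$. Its chosen edge then lies in $W$ with probability at least $\delta/20$. Hence, with probability at least $(\delta/80)^{|T|}$, all chosen mixers are ripe and $T\subset W$.

Assume this happens and take $u=u_T$. By (2.1), $\mathcal E(\mathbb Z^d)\le|T|$. For a chosen mixer $g$ belonging to $z\in Y'$,
$$u(g)\le|u(g)-U_s(\Delta_z)|+|U_s(\Delta_z)-U(z')|+|U(z')| .$$
Sum this over the chosen mixers.

For the first term use (5.2). The cubes $Q_n^*$ of different mixers are disjoint when $\ell_n\le L^{1/3}$, and overlap at most $k$ times otherwise. By Cauchy–Schwarz, the sum is at most $|T|(\xi/2+C\sqrt kL^{-1/9})$. By Lemma 5.2 and (5.5), the other two terms contribute at most $C|T|\sqrt k\,(L^{-1/4}+\ell^{-1/6})$. So for large $n_2$,
$$\sum_{e\in T}u_T(e^+)\le\xi|T| .$$

Proposition 2.2 holds for each fixed $T$. Averaging it over $T$ gives
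$$(\delta/80)^{|T|}\,\mu(\mathcal A\mid\mathcal H)\le(\Theta\xi)^{|T|},\qquad\text{so}\qquad\mu(\mathcal A\mid\mathcal H)\le e^{-k|Y'|}.$$
Summing over all choices,
$$\mathbf E\,\mu(z_0\text{ is not ordered})\le\sum_{n\ge0}(2C)^{2^n}\Big(\chi^{2^{n-1}}+\big(m^{d+3}e^{-k}\big)^{2^{n-1}}\Big)=o(1).$$

Fix $n_2$ so that this is at most $\varepsilon/2$, and put $\beta_0=\tau+1$. By Lemma 5.1(i), an ordered district meeting $V_N$ contains at most $2\delta m^d\le\varepsilon m^d/2$ points of $\eta_0\cap\mathcal C$. The sites outside $\mathcal C$ have mean density at most $1-P_\infty$. Summing over districts and letting $N\to\infty$ proves the theorem. ∎

### 5.4 Proof of Theorem 1.1

At field $h\ge0$, a cluster of $n$ spins has mean total magnetization at most $\min(n,hn^2)$. Hence, for every $K$,
$$\partial_hf(\beta,h)\le\mathbf P(\text{the cluster of }0\text{ has more than }K\text{ sites})+hK .$$
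Letting $h\downarrow0$ and then $K\to\infty$ gives $m^*\le P_\infty$.

For the lower bound take $\theta=2$. Tóth's formula [T] states that
$$\operatorname{Tr}e^{-\beta H_N+2h\sum_xS_x^3}=e^{h|V_N|}\,\mathcal B\Big[\prod_\gamma\big(1+e^{-2h|\gamma|}\big)\Big],$$
where $\gamma$ runs over the cycles produced by the bridges inside $V_N$. Let $Z(h)$ be the same expectation with $\gamma$ running over the inner cycles of $\sigma$.

The two products agree when no bridge leaves $V_N$. For $h\ge0$, each bridge that leaves $V_N$ changes the second product by a factor of at most $4$. So the logarithms of the two expectations differ by $O(\beta N^{d-1})$.

Since $(1+e^{-2x})/2\ge e^{-x}$, Jensen's inequality gives
$$Z(h)/Z(0)\ge\mu\big(e^{-h|\eta_0|}\big)\ge e^{-h\mu(|\eta_0|)} .$$
Theorem 1.2 now yields $f(\beta,h)-f(\beta,0)\ge h(P_\infty-\varepsilon)$ for all $h>0$ and $\beta\ge\beta_0$. Thus $m^*\ge P_\infty-\varepsilon$. ∎

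## Appendix A: Displacement of strands

**Lemma A.1.** *For every $\omega$, every cube $B$ of side at most $9m$, and every $a\ge m$, we have, for large $n_2$,*
$$\mathcal B(F(B)>a)\le\exp(-ca\,r^2/\tau)\le\exp(-c'aM^{1/4}).$$

*Proof.* We use the forward–backward decomposition of Lyons and Zheng [LZ]. Let $X_i$ be the strands of the process in $B$, let $\varphi$ be a coordinate function, and let $\mathsf L$ be the generator of a single strand. Then
$$\mathsf M_i(t)=\varphi(X_i(t))-\int_0^t\mathsf L\varphi(X_i(s))\,ds$$
is a martingale.

The time-reversed process has the same law. It gives martingales $\mathsf M_i^*$, indexed by the final positions of the strands. Over any time interval, twice the increment of $\varphi$ along a strand is the difference of the increments of its two martingales.

So if $F(B)>a$, there are a coordinate and a direction of time for which the martingales have, in total, at least $b=\lceil a/2d\rceil$ non-overlapping increments of absolute value at least $r$. Cut each martingale at the successive stopping times at which it has moved by at least $r/2$. At least $b$ of these moves are completed by time $\tau$.

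Prescribe how many initial moves each strand makes, $b$ in total, and prescribe their signs. There are at most $(2|B|)^b$ choices. The sum of the prescribed signed increments, stopped at time $\tau$, is a martingale. Its jumps have size at most $2$ and occur at rate at most $2db$. It therefore reaches $br/2$ with probability at most
$$\exp(-\lambda br/2+C\lambda^2b\tau)\qquad\text{for }0<\lambda\le1 .$$
Take $\lambda=cr/\tau$. Since $r^2/\tau\sim M^{1/4}$ is much larger than $\log m$, the number of choices is absorbed. ∎

## References

[AKM] R. Adamczak, M. Kotowski, P. Miłoś, Phase transition for the interchange and quantum Heisenberg models on the Hamming graph, arXiv:1808.08902.

[BBL] J. Borcea, P. Brändén, T. Liggett, Negative dependence and the geometry of polynomials, J. Amer. Math. Soc. 22 (2009).

[DG] P. Dario, C. Garban, Phase transitions for the XY model in non-uniformly elliptic and Poisson–Voronoi environments, preprint (2023).

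[DLM] M. Dereziński, F. Liang, M. Mahoney, Exact expressions for double descent and implicit regularization via surrogate random design, NeurIPS (2020).

[DM] M. Disertori, M. Mihailescu, Asymptotic long-range order for the XY-model on random geometric graphs, arXiv:2609.02618.

[ES] D. Elboim, A. Sly, Infinite cycles in the interchange process in five dimensions, arXiv:2211.17023.

[G] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.

[GK] H.-O. Georgii, T. Küneth, Stochastic comparison of point random fields, J. Appl. Probab. 34 (1997).

[GS] C. Garban, T. Spencer, Continuous symmetry breaking along the Nishimori line, J. Math. Phys. 63 (2022).

[HS] C. Hurst, S. Sherman, Griffiths' theorems for the ferromagnetic Heisenberg model, Phys. Rev. Lett. 22 (1969).

[K] A. Klippel, Macroscopic loops in the random loop model on sparse random graphs, arXiv:2604.20514.

[KOV] C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, Comm. Pure Appl. Math. 42 (1989).

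[LY] T.-Y. Lee, H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks, Ann. Probab. 26 (1998).

[LZ] T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Astérisque 157–158 (1988).

[O1] OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet, preprint (2026), github.com/openai/math.

[O2] OpenAI, Bloch's law for finite-range Heisenberg ferromagnets in three dimensions, preprint (2026), github.com/openai/math.

[Pi] A. Pisztora, Surface order large deviations for Ising, Potts and percolation models, Probab. Theory Related Fields 104 (1996).

[Po] R. Poudevigne, Macroscopic cycles for the interchange and quantum Heisenberg models on random regular graphs, arXiv:2209.13370.

[R] B. Ráth, A short proof of the phase transition for the vacant set of random interlacements, Electron. Commun. Probab. 20 (2015).

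[S] O. Schramm, Compositions of random transpositions, Israel J. Math. 147 (2005).

[T] B. Tóth, Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet, Lett. Math. Phys. 28 (1993).
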